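\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Triple averages and higher correlations]{Almost uniform convergence of triple averages and arbitrary higher correlations for von Neumann dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

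\begin{abstract}
Let $\alpha$ be a trace-preserving automorphism of a finite von Neumann algebra $(\M,\tau)$. Austin, Eisner and Tao studied convergence and recurrence for the correlations $\tau(a\alpha^n(a)\cdots\alpha^{(k-1)n}(a))$. They left open convergence for $k=3$ without ergodicity or with several commuting automorphisms, and recurrence for even $k\geq4$.

We settle these questions. For any commuting trace-preserving automorphisms $\alpha,\beta$ and any $a,b\in\M$, the averages $\frac1N\sum_{n=1}^N\alpha^n(a)\beta^n(b)$ converge in $L^2(\tau)$ and almost uniformly, and they obey a jump inequality with the optimal exponent. The abelian case gives almost everywhere convergence for two commuting transformations. The proof builds on OpenAI's heat flow method for the triangular Hilbert transform. For each $k\geq4$, on the other hand, every bounded complex sequence is the correlation sequence of a positive element in a mixing system.
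\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Multiple averages}

Let $S,T$ be commuting invertible measure-preserving transformations of a probability space $(X,\mu)$, and let $f,g\in L^\infty(X)$. The averages
\begin{equation}\label{classical}
\frac1N\sum_{n=1}^N f(S^nx)\,g(T^nx)
\end{equation}
belong to the theory of multiple recurrence begun by Furstenberg \cite{Fur}. Conze and Lesigne \cite{CL} proved that they converge in $L^2(X)$, and Tao \cite{Tao} extended this to any number of commuting transformations. Norm-variation estimates were obtained for two transformations by Durcik, Kova\v c, \v Skreb and Thiele \cite{DKST}, and for any number in \cite{vD}.

Bourgain \cite{Bou} proved almost everywhere convergence when $S,T$ are powers of one transformation; see \cite{BD} for recent quantitative forms. For a general commuting pair, almost everywhere convergence has been a long-standing problem, as discussed in \cite{DKST}.

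\subsection{Non-commutative analogues}

Throughout, $\M$ is a von Neumann algebra with a faithful normal tracial state $\tau$. We use the terminology of Austin, Eisner and Tao \cite{AET}.

\begin{definition}[Convergence and recurrence]
A \emph{shift} is a $\tau$-preserving $*$-automorphism $\alpha$ of $\M$, and $(\M,\tau,\alpha)$ is then a \emph{von Neumann dynamical system}. It is \emph{ergodic} if $\alpha$ fixes only the scalars, and \emph{mixing} if $\tau(x\alpha^n(y))\to\tau(x)\tau(y)$ for all $x,y\in\M$. Let $k\geq2$.
\begin{itemize}
\item \emph{Convergence in norm} of order $k$ means that the averages
\[\frac1N\sum_{n=1}^N\alpha^n(a_1)\cdots\alpha^{(k-1)n}(a_{k-1})\]
converge in $L^2(\tau)$ for all $a_i\in\M$. \emph{Weak convergence} means that their traces against each $a_0\in\M$ converge.
\item \emph{Recurrence on average} of order $k$ means that, for each non-zero $a\geq0$, the Ces\`aro means of $\Re\tau(a\alpha^n(a)\cdots\alpha^{(k-1)n}(a))$ have positive lower limit. \emph{Recurrence on a dense set} means that this sequence exceeds a positive constant on a set of positive lower density.
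\end{itemize}
\end{definition}

Following work of Niculescu, Str\"oh and Zsid\'o \cite{NSZ} and others, it was shown in \cite{AET} that asymptotically abelian systems have all four properties for every $k$. For ergodic systems and $k=3$, that paper proves convergence in norm and recurrence on a dense set; weak convergence is due to Fidaleo \cite{Fid}. It also gives several counterexamples, recorded in Table \ref{table}, and poses three problems.
\begin{enumerate}
\item Does convergence hold for $k=3$ without ergodicity?
\item Does it hold for $k=3$ when $1,\alpha,\alpha^2$ are replaced by arbitrary commuting shifts $\alpha_0,\alpha_1,\alpha_2$?
\item Do ergodic systems have recurrence on a dense set for even $k\geq4$?
\end{enumerate}
We show that the answers are yes, yes and no.

\subsection{Positive results}

For commuting shifts $\alpha,\beta$ and $a,b\in\M$, write
\[A_N=A_N(a,b):=\frac1N\sum_{n=1}^N\alpha^n(a)\beta^n(b).\]
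The first problem is the case $\beta=\alpha^2$. The second is the case $\alpha=\alpha_0^{-1}\alpha_1$, $\beta=\alpha_0^{-1}\alpha_2$.

We will obtain the non-commutative form of pointwise convergence used by Lance \cite{Lan}. A sequence $x_N$ converges to $x$ \emph{almost uniformly} if for each $\eps>0$ there is a projection $e$ with $\tau(1-e)\leq\eps$ and $\|(x_N-x)e\|\to0$ in operator norm. By Egorov's theorem, this is almost everywhere convergence when $\M=L^\infty(X)$. The following quantity measures such convergence.

\begin{definition}[Jump count]
Let $\rk(x)$ be the trace of the right support projection of $x\in\M$. For a sequence $(x_N)$ in $\M$ and $\lambda>0$, set
\[J_\lambda((x_N)):=\inf\Big\{\sum_N\rk(y_{N+1}-y_N):\ y_N\in\M,\ \sup_N\|x_N-y_N\|\leq\lambda\Big\}.\]
\end{definition}

When $\M=L^\infty(X)$, the sum is the expected number of times that $y_N$ changes its value. Thus $J_\lambda$ bounds the expected number of successive jumps of $(x_N)$ of size greater than $2\lambda$.

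\begin{theorem}[Jump inequality for triple averages]\label{main}
There is an absolute constant $C$ such that, for all commuting shifts $\alpha,\beta$ of $(\M,\tau)$, all $a,b\in\M$ and all $\lambda>0$,
\[J_\lambda\big((A_N(a,b))_{N\geq1}\big)\leq C\,\frac{\|a\|^2\|b\|^2}{\lambda^2}.\]
\end{theorem}

The order $\lambda^{-2}$ is optimal, even for abelian $\M$ and $b=1$; see Section \ref{closing}.

\begin{corollary}[Convergence of triple averages]\label{conv}
For all commuting shifts $\alpha,\beta$ and all $a,b\in\M$, the averages $A_N(a,b)$ converge almost uniformly, and in $L^p(\tau)$ for $1\leq p<\infty$. In particular, the averages \eqref{classical} converge almost everywhere.
\end{corollary}

The proof has three parts. The first, in Sections \ref{traces} and \ref{smooth}, treats averages with a smooth weight. Its method is the heat flow of matrix energies by which OpenAI \cite{OA1,OA2} recently bounded the triangular Hilbert transform. From \cite{OA2} we take the energy $\Tr P^{3/2}$, the mixed trace inequality, the dissipation estimate, the entrywise bound for changes of energy, and the rescaling of the dual function. Averaging over displaced Gaussian centres is also used there. The main theorems of those papers concern scalar functions in $L^3(\R^2)$ and the odd kernel $1/t$. We give full proofs of the versions needed here, for matrices over $\M$ and an even kernel of integral one. We have not found the abelian case of Corollary \ref{conv} stated elsewhere, but it is close to \cite{OA2} and may well follow from the estimates there.

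The second part, in Section \ref{jumps}, turns the resulting dual estimate into a bound for $J_\lambda$, and hence into almost uniform convergence. The third, in Section \ref{general} and Appendix \ref{spectral}, removes the smooth weight at the cost of a constant. For comparison, the count estimate for sharp truncations in \cite{OA2} loses a logarithm, although it allows $L^3$ functions where we require bounded elements.

\subsection{Negative results}

For $k\geq4$, boundedness is the only constraint on a correlation sequence.

\begin{theorem}[Arbitrary correlations for $k\geq4$]\label{universal}
Let $k\geq4$, and let $(z_n)_{n\geq1}$ be a bounded sequence of complex numbers. Then there are a mixing system $(\M,\tau,\alpha)$ and a positive invertible $a\in\M$ such that
\[\tau\big(a\,\alpha^n(a)\cdots\alpha^{(k-1)n}(a)\big)=z_n\qquad\text{for all }n\geq1.\]
\end{theorem}

Taking $z_n=-1$ answers the third problem. The theorem strengthens both the non-convergence examples of \cite{AET} and its examples of negative correlations for odd $k\geq5$. We prove it in Section \ref{counter}, using a variant of the square groups of \cite{AET} together with tensor powers. Table \ref{table} shows the resulting classification.

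\begin{table}[ht]
\caption{Validity of each property for all systems of the given type. Starred entries are proved here. The others are in \cite{AET}, apart from Lance's theorem \cite{Lan} for $k=2$.}\label{table}
\begin{tabular}{|l|c|c|c|c|}
\hline
&Almost unif.&Norm, weak&Recur.\ avg.&Recur.\ dense\\
\hline
$k=2$&Yes&Yes&Yes&Yes\\
$k=3$, ergodic&Yes$^*$&Yes&No&Yes\\
$k=3$, general&Yes$^*$&Yes$^*$&No&No\\
$k\geq4$ even, ergodic&No&No&No$^*$&No$^*$\\
$k\geq5$ odd, ergodic&No&No&No&No\\
\hline
\end{tabular}
\end{table}

\textbf{Notational remark.} We write $\|x\|$ for the operator norm, $\|x\|_p=\tau(|x|^p)^{1/p}$, $\langle x,y\rangle=\tau(x^*y)$ and $\N=\{1,2,\dots\}$. The notation $U\lesssim V$ means $U\leq CV$ for an absolute constant $C$. Products over sets of integers are taken in increasing order.

\section{Counterexamples}\label{counter}

Fix $k\geq4$. For a countable group $G$, let $LG$ be its group von Neumann algebra, with the trace that vanishes on the non-identity group elements. An automorphism $T$ of $G$ induces a shift $\alpha$ of $LG$. Call $T$ \emph{aperiodic} if no non-zero power of $T$ fixes a non-identity element. In that case $\alpha$ is mixing. Indeed, for $g,h\in G$ with $h\neq\id$, the product $gT^n(h)$ is the identity for at most one $n$, and the group elements span a dense subspace of $L^2(\tau)$.

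\subsection{Small correlations}

The next proposition is proved in Appendix \ref{groups}.

\begin{proposition}[Independent progression relations]\label{group}
Let $(E_\sigma)$ be a countable family of subsets of $\N$. There are a countable group $G$, an aperiodic automorphism $T$, and elements $e_j^\sigma$, $0\leq j<k$, with the following property. Let $n\in\N$, let $S\subset\{0,\dots,k-1\}$ be non-empty, and for each $j\in S$ let $x_j$ be one of the symbols $(e_i^\sigma)^{\pm1}$. Then
\[\prod_{j\in S}T^{jn}(x_j)=\id\]
if and only if $|S|=k$ and there is a $\sigma$ with $n\in E_\sigma$ and $x_j=e_j^\sigma$ for all $j$.
\end{proposition}

\begin{lemma}[Prescribing small correlations]\label{small}
There is $\delta=\delta(k)>0$ such that, for every sequence $(\zeta_n)_{n\geq1}$ with $|\zeta_n|\leq\delta$, one can find a countable group $G$, an aperiodic $T$, and a self-adjoint $b\in LG$ with $\|b\|\leq1$ and
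\[\tau\Big(\prod_{j\in S}\alpha^{jn}(b)\Big)=\begin{cases}\zeta_n&\text{if }|S|=k,\\0&\text{if }0<|S|<k\end{cases}\]
for all $n\in\N$ and $S\subset\{0,\dots,k-1\}$.
\end{lemma}

\begin{proof}
Expand in binary the positive and negative parts of the real and imaginary parts of $\zeta_n/\delta$. This gives sets $E_\sigma\subset\N$, indexed by $\sigma=(u,l)\in\{\pm1,\pm\ii\}\times\N$, with
\[\zeta_n=\sum_{\sigma=(u,l)}\delta u2^{-l}\,1_{E_\sigma}(n).\]
Apply Proposition \ref{group}, choose complex numbers $\eta_\sigma$ with $\eta_\sigma^k=\delta u2^{-l}$, and set
\[b:=\sum_\sigma\sum_{j=0}^{k-1}\big(\eta_\sigma e_j^\sigma+\overline{\eta_\sigma}(e_j^\sigma)^{-1}\big).\]
The coefficients have total absolute value $8k\delta^{1/k}\sum_l2^{-l/k}$, which is at most $1$ for small $\delta$. Expanding the product and using the proposition gives trace $0$ when $0<|S|<k$, and trace $\sum_\sigma\eta_\sigma^k1_{E_\sigma}(n)=\zeta_n$ when $|S|=k$.
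\end{proof}

\subsection{Amplification by tensor powers}

\begin{proof}[Proof of Theorem \ref{universal}]
By scaling $a$, we may assume $|z_n|\leq1$. The numbers $z_n+1-2^k$ have modulus in $[2^k-2,2^k]$, so they have a bounded sequence of logarithms $l_n$. Choose $m\in\N$ so large that $\zeta_n:=e^{l_n/m}-1$ satisfies $|\zeta_n|\leq\delta$ for all $n$, and apply Lemma \ref{small}.

The diagonal action of $T$ on $G^m$ is aperiodic, so it defines a mixing shift of $\M:=L(G^m)=(LG)^{\otimes m}$. Put $c:=(1+b)^{\otimes m}\geq0$. The trace of $\prod_{j\in S}\alpha^{jn}(c)$ is $1$ for every proper subset $S$ of $\{0,\dots,k-1\}$, and is $(1+\zeta_n)^m=z_n+1-2^k$ for the full set. Hence $a:=1+c$ is positive and invertible, and
\[\tau\Big(\prod_{j=0}^{k-1}\alpha^{jn}(a)\Big)=(2^k-1)+(z_n+1-2^k)=z_n.\qedhere\]
\end{proof}

\section{Jump counts in finite von Neumann algebras}\label{jumps}

We will repeatedly use the bound $\tau(\bigvee e_i)\leq\sum\tau(e_i)$ for projections $e_i$. It shows that $\rk$ is countably subadditive. Note also that repeating terms of a sequence does not increase $J_\lambda$.

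\begin{lemma}[Basic bounds]\label{basic}
Let $x=(x_j)_{j\geq0}$ be a sequence in $\M$.
\begin{enumerate}
\item[(i)] If $x=\sum_\ell x^{(\ell)}$, with finitely many non-zero summands at each index, and $\sum_\ell\lambda_\ell\leq\lambda$, then $J_\lambda(x)\leq\sum_\ell J_{\lambda_\ell}(x^{(\ell)})$.
\item[(ii)] $J_\lambda(x)\leq2\lambda^{-2}\sum_j\|x_j\|_2^2$.
\item[(iii)] $J_\lambda(x)\leq\lambda^{-1}\sum_j\|x_{j+1}-x_j\|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), add the approximating sequences; the sums converge in norm. For (ii), take $y_j:=x_j1_{(\lambda,\infty)}(|x_j|)$, which has $\rk(y_j)\leq\lambda^{-2}\|x_j\|_2^2$.

For (iii) we truncate successively, in the spirit of Cuculescu \cite{Cuc}. Set $r_0:=0$, and for $j\geq1$ set
\[u_j:=r_{j-1}+x_j-x_{j-1},\qquad t_j:=u_j1_{(\lambda,\infty)}(|u_j|),\qquad r_j:=u_j-t_j.\]
Then $\|r_j\|\leq\lambda$, and $y_j:=x_j-r_j$ satisfies $y_j-y_{j-1}=t_j$. Moreover
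\[\|r_j\|_1+\lambda\rk(t_j)\leq\|u_j\|_1\leq\|r_{j-1}\|_1+\|x_j-x_{j-1}\|_1.\]
Summing over $j$ proves the claim.
\end{proof}

The next criterion follows the description of classical jump inequalities by real interpolation, due to Pisier and Xu \cite{PX} and developed in \cite{MSZ}.

\begin{lemma}[Dual criterion]\label{dual}
Let $C_0\geq1$. Suppose that
\begin{equation}\label{dualest}
\Big|\sum_{j=1}^m\tau\big((x_j-x_{j-1})c_j\big)\Big|\leq C_0\Big(1+\eta\sum_{j=1}^{m-1}\|c_{j+1}-c_j\|_1\Big)
\end{equation}
whenever $m\in\N$, $0<\eta\leq1$ and $c_1,\dots,c_m\in\M$ have norm at most $\eta$. Then $J_{2\lambda}(x)\leq C_0^2\lambda^{-2}$ for $0<\lambda\leq1$.
\end{lemma}

\begin{proof}
Let $\|c_j\|\leq1$. Applying \eqref{dualest} to $\eta c_j$ with $\eta=\lambda/C_0$ gives
\begin{equation}\label{rescaled}
\Big|\sum_{j=1}^m\tau\big((x_j-x_{j-1})c_j\big)\Big|\leq\frac{C_0^2}\lambda+\lambda\sum_{j=1}^{m-1}\|c_{j+1}-c_j\|_1.
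\end{equation}
Equip $L^1(\tau)^m$ with the sum norm, so that its dual is $\M^m$ with the maximum norm. Consider the convex set of vectors $(z_j-z_{j-1})_{j=1}^m$ with $\|z_0\|,\dots,\|z_m\|\leq\lambda$. By summation by parts, the supremum of $\Re\sum_j\tau((z_j-z_{j-1})c_j)$ over this set is
\[\lambda\Big(\|c_1\|_1+\sum_{j=1}^{m-1}\|c_{j+1}-c_j\|_1+\|c_m\|_1\Big).\]
By \eqref{rescaled} and the Hahn--Banach theorem, the distance from $(x_j-x_{j-1})_{j=1}^m$ to the set is therefore at most $C_0^2/\lambda$.

Choose vectors attaining this bound to within $1/m$, and take a weak* cluster point of the corresponding $z_j$ as $m\to\infty$. Since $\|\cdot\|_1$ is weak* lower semicontinuous on $\M$, we obtain an infinite sequence $z$ with $\|z_j\|\leq\lambda$ such that $y:=x-z$ has $\sum_j\|y_{j+1}-y_j\|_1\leq C_0^2/\lambda$. Lemma \ref{basic}(iii) gives $J_{2\lambda}(x)\leq J_\lambda(y)\leq C_0^2\lambda^{-2}$.
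\end{proof}

\begin{lemma}[Finite jump counts imply convergence]\label{au}
If $(x_N)$ is bounded and $J_\lambda((x_N))<\infty$ for every $\lambda>0$, then $x_N$ converges to an element of $\M$ almost uniformly and in $L^p(\tau)$ for $1\leq p<\infty$.
\end{lemma}

\begin{proof}
Fix $\eps>0$. For each $m\in\N$, choose a sequence $y^{(m)}$ within $1/m$ of $(x_N)$ and an index $N_m$ with
\[\sum_{N\geq N_m}\rk\big(y^{(m)}_{N+1}-y^{(m)}_N\big)\leq2^{-m}\eps.\]
Let $1-e$ be the join of the right supports of all the increments in these sums. Then $\tau(1-e)\leq\eps$, and $\|(x_N-x_{N'})e\|\leq2/m$ for $N,N'\geq N_m$. Consequently
\[\limsup_{N,N'\to\infty}\|x_N-x_{N'}\|_p\leq2\eps^{1/p}\sup_N\|x_N\|.\]
As $\eps$ is arbitrary, $x_N$ converges in each $L^p(\tau)$, and its limit $x$ lies in $\M$ by boundedness. The sequence $x_Ne$ is Cauchy in operator norm, and its limit must be $xe$.
\end{proof}

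Thus Corollary \ref{conv} follows from Theorem \ref{main}.

\section{Trace inequalities}\label{traces}

This section gives operator-valued versions of inequalities from \cite[Section 3]{OA2}. All matrices are finite and have entries in $\M$. We write $\Tr$ for the sum of the traces of the diagonal entries, and take $L^p$ norms of matrices with respect to $\Tr$.

For $P\geq0$ and $Z=Z^*$ of the same size, define
\begin{equation}\label{Qdef}
Q(P;Z):=\sup_{Y=Y^*}\big\{2\Tr(ZY)-2\Tr(P^{1/2}Y^2)\big\}\in[0,\infty].
\end{equation}
Suppose that $P$ is invertible, and let $S=P^{1/2}$. The equation $SY+YS=Z$ has the unique solution $Y=\int_0^\infty e^{-tS}Ze^{-tS}\,dt$. Completing the square gives
\[Q(P;Z)=\Tr(ZY)=2\Tr(SY^2).\]
So $Q(P;\cdot)$ is a non-negative quadratic form, with associated bilinear form $Q(P;Z,Z')=\Tr(Z'Y)$. For a smooth family of positive invertible $P$ we have $S\,\partial S+(\partial S)S=\partial P$, and hence
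\begin{equation}\label{hess}
\begin{aligned}
\partial\big(\tfrac23\Tr P^{3/2}\big)&=\Tr(P^{1/2}\partial P),\\
\partial'\partial\big(\tfrac23\Tr P^{3/2}\big)&=\Tr(P^{1/2}\partial'\partial P)+Q(P;\partial P,\partial'P).
\end{aligned}
\end{equation}

\begin{lemma}[Order and compression]\label{order}
Let $P,P'\geq0$ and $Z=Z^*$.
\begin{enumerate}
\item[(i)] If $P\leq\mu P'$ with $\mu>0$, then $Q(P';Z)\leq\mu^{1/2}Q(P;Z)$. Also $Q(P+\eps;Z)$ increases to $Q(P;Z)$ as $\eps\downarrow0$.
\item[(ii)] For $2\times2$ block matrices, $Q(P;Z)\geq Q(P_{11};Z_{11})+Q(P_{22};Z_{22})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The square root is operator monotone, so the inequality in (i) follows by rescaling $Y$ in \eqref{Qdef}. The limit follows by exchanging two suprema. For (ii), restrict \eqref{Qdef} to block diagonal $Y$, and note that $((P^{1/2})_{ii})^2\leq P_{ii}$ implies $(P^{1/2})_{ii}\leq P_{ii}^{1/2}$.
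\end{proof}

Let $u,v,w$ denote elements of $\Z/3\Z$. Given square matrices $W_{vw}=W_{wv}^*$ of one size, for $v\neq w$, put
\begin{equation}\label{stars}
R_v:=[\,W_{v,v+1}\ \ W_{v,v-1}\,],\qquad P_v:=R_vR_v^*=\sum_{w\neq v}W_{vw}W_{wv}.
\end{equation}
The scalar case of the next estimate is proved in \cite{OA2} by ordering an eigenbasis. The proof below does not need one.

\begin{proposition}[Mixed trace inequality]\label{mixed}
If $D_0,D_1,D_2$ are self-adjoint and have norm at most $d$, then
\[|\Tr(D_0W_{01}D_1W_{12}D_2W_{20})|\leq d\sum_vQ(R_v^*R_v;R_v^*D_vR_v).\]
\end{proposition}

\begin{proof}
Fix $0<\eps\leq1$. Let $S_v:=(P_v+\eps)^{1/2}$, let $Y_v$ solve $S_vY_v+Y_vS_v=S_vD_vS_v$, and put
\[q_v:=2\Tr(S_vY_v^2)=\Tr(S_vD_vS_vY_v).\]
The integral formula for $Y_v$ shows that $\pm Y_v\leq dS_v/2$. Writing $Y_v^\pm$ for its positive and negative parts, we obtain
\begin{equation}\label{cubic}
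\|Y_v\|_3^3=\Tr\big(Y_v(Y_v^+)^2\big)-\Tr\big(Y_v(Y_v^-)^2\big)\leq\tfrac d2\Tr(S_vY_v^2)=\tfrac d4q_v.
\end{equation}
By \eqref{stars}, both $S_v^{-1}W_{vw}$ and $W_{vw}S_w^{-1}$ are contractions. The three lines theorem, applied to $z\mapsto S_v^{-z}W_{vw}S_w^{z-1}$, shows that $S_v^{-1/2}W_{vw}S_w^{-1/2}$ is a contraction too.

Now split $D_v=D_v'+D_v''$, where $D_v':=S_v^{-1}Y_v$ and $D_v'':=Y_vS_v^{-1}$, and expand the trace into eight terms. Consider the two terms that use only the $D_v'$ or only the $D_v''$. In these, each $S_v^{-1}$ combines with an adjacent $W$ to give a contraction. By H\"older's inequality and \eqref{cubic}, each is at most $\prod_v\|Y_v\|_3\leq\frac d{12}\sum_vq_v$ in modulus.

In each other term there is exactly one $v$ for which $D_v'$ and $D_{v+1}''$ both occur. Summing over the choice at $v+2$, these six terms combine into three. The one with $v=0$ is
\[\Tr\big(Y_0W_{01}Y_1\,(S_1^{-1}W_{12})\,D_2\,(W_{20}S_0^{-1})\big).\]
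Its modulus is at most
\[d\|Y_0W_{01}Y_1\|_1\leq d\|Y_0S_0^{1/2}\|_2\|S_1^{1/2}Y_1\|_2\leq\tfrac d4(q_0+q_1).\]
The other two are estimated in the same way. The original trace thus has modulus at most $d\sum_vq_v$.

It remains to bound $q_v$, and we drop the subscript. Take the polar decomposition $R=P^{1/2}U$, so that $(R^*R)^{1/2}=U^*P^{1/2}U$. Testing \eqref{Qdef} on $U^*YU$ gives
\[Q(R^*R;R^*DR)\geq2\Tr(P^{1/2}DP^{1/2}Y)-2\Tr(P^{1/2}YUU^*Y).\]
Since $\|S-P^{1/2}\|\leq\eps^{1/2}$ and $Y$ is bounded uniformly in $\eps$, the first term on the right is $2q+o(1)$ as $\eps\to0$. The subtracted term is at most $2\Tr(SY^2)=q$. Hence $q\leq Q(R^*R;R^*DR)+o(1)$, and we let $\eps\to0$.
\end{proof}

\section{The case of smooth averages}\label{smooth}

From here until the end of Section \ref{general}, and in Appendix \ref{spectral}, we assume $\|a\|,\|b\|\leq1$ and write $\xi_n:=\alpha^n(a)\beta^n(b)$.

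Let $g_s(t):=(2\pi s)^{-1/2}e^{-t^2/(2s)}$, so that $\partial_sg_s=\frac12g_s''$. With $\nu:=25/2$, define
\[K_s:=g_{\nu s}-\frac{\nu s}2g_{\nu s}'',\qquad B_j:=\sum_{n\in\Z}K_{4^j}(n)\xi_n\quad(j\geq0).\]
Then $K_1$ is a Schwartz function of integral one, $K_s(t)=s^{-1/2}K_1(s^{-1/2}t)$, and
\begin{equation}\label{Kder}
\partial_sK_s=-\frac{\nu^2s}4g_{\nu s}''''=-\frac{\nu^2s}4\,g_{4s}'*g_{4s}'*g_{4s}'*g_{s/2}'.
\end{equation}

\begin{proposition}[Jumps of smooth averages]\label{smoothjump}
For $0<\lambda\leq1$ we have $J_\lambda((B_j))\lesssim\lambda^{-2}$.
\end{proposition}

We will verify the hypothesis of Lemma \ref{dual}, first for finite matrices.

\subsection{The energy}

Fix $L\in\N$. Let $F=(F_{vw})_{v\neq w}$ consist of matrices $F_{vw}=F_{wv}^*$ indexed by $\{-L,\dots,L\}$, all of whose entries have norm at most $1$. Let $\kappa=(\kappa_0,\kappa_1,\kappa_2)$ be a permutation of $(4,5,5)$. For $s\geq1$ and $p\in\R^3$, set
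\[\omega_v:=\diag_x\big(g_{\kappa_vs}(x-p_v)\big),\qquad D_v:=\omega_v^{-1}\partial_{p_v}\omega_v,\qquad W_{vw}:=\omega_v^{1/2}F_{vw}\omega_w^{1/2},\]
and define $R_v,P_v$ by \eqref{stars}. For a function $f$ of $p$, write
\[[f]_s:=\int_{\R^3}f(p)\,g_s(p_0+p_1+p_2)\,dp.\]
The diagonal entries $\omega_v(x)$ satisfy
\begin{equation}\label{weights}
\sum_x\omega_v(x)\leq2,\qquad[\omega_v(x)\omega_w(y)]_s=1\quad(v\neq w).
\end{equation}
Define
\[\E^\kappa(s):=\tfrac23\sum_v[\Tr P_v^{3/2}]_s,\qquad Q_v^\kappa:=Q(R_v^*R_v;R_v^*D_vR_v),\]
and let $\E(s)=\E(s;F)$ be the sum of $\E^\kappa(s)$ over the three choices of $\kappa$. By \eqref{weights} we have $\|W_{vw}\|\leq2$ and $[\Tr P_v]_s\lesssim L^2$. Therefore
\begin{equation}\label{size}
0\leq\E(s)\lesssim L^2.
\end{equation}

\begin{lemma}[Dissipation]\label{dissipation}
For $1\leq s<s'$,
\[\int_s^{s'}\sum_v[Q_v^\kappa]_t\,dt\leq4\big(\E^\kappa(s)-\E^\kappa(s')\big).\]
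\end{lemma}

\begin{proof}
Fix $0<\eps\leq1$, and put
\[f_v:=\tfrac23\Tr\big((P_v+\eps)^{3/2}-\eps^{3/2}\big)=\tfrac23\Tr\big((R_v^*R_v+\eps)^{3/2}-\eps^{3/2}\big).\]
For $w\neq v$, let $Z_{vw}:=\partial_{p_w}P_v=W_{vw}D_wW_{wv}$. Set
\[Q_{vw}:=Q(P_v+\eps;Z_{vw})\quad(w\neq v),\qquad Q_{vv}:=Q(R_v^*R_v+\eps;R_v^*D_vR_v).\]

The matrix $P_v$ is affine in $\omega_w$ for $w\neq v$, and $R_v^*R_v$ is linear in $\omega_v$. Each weight solves $2\partial_s\omega_w=\kappa_w\partial_{p_w}^2\omega_w$. We apply \eqref{hess} to the first formula for $f_v$ when $w\neq v$, and to the second when $w=v$. The chain rule then gives
\begin{equation}\label{heat}
2\partial_sf_v=\sum_w\kappa_w\big(\partial_{p_w}^2f_v-Q_{vw}\big).
\end{equation}
Since $\partial_{p_{v+1}}\partial_{p_{v-1}}P_v=0$, we also have
\begin{equation}\label{cross}
\partial_{p_{v+1}}\partial_{p_{v-1}}f_v=Q(P_v+\eps;Z_{v,v+1},Z_{v,v-1})\leq\tfrac12\sum_{w\neq v}Q_{vw}.
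\end{equation}
The diagonal blocks of $R_w^*R_w$ are the matrices $W_{vw}W_{wv}\leq P_v$ for $v\neq w$, and those of $R_w^*D_wR_w$ are the $Z_{vw}$. So Lemma \ref{order} gives
\begin{equation}\label{super}
\sum_{v\neq w}Q_{vw}\leq Q_{ww}.
\end{equation}

For fixed $L$ and $\eps$, and locally uniformly in $s$, the function $f_v$ and its derivatives of order at most two are $O(\sum_{w\neq v}e^{-c(p_v^2+p_w^2)})$ for some $c>0$. After multiplication by $g_s(p_0+p_1+p_2)$ or its derivatives, they decay like a Gaussian on $\R^3$. We may therefore differentiate under the integral and integrate by parts. In particular, for all $u,w$,
\[[\partial_{p_u}\partial_{p_w}f_v]_s=\int_{\R^3}f_v\,g_s''(p_0+p_1+p_2)\,dp=:I_v.\]
As $\sum_w\kappa_w=14$, equation \eqref{heat} and the heat equation for $g_s$ yield
\[2\frac d{ds}[f_v]_s=15I_v-\sum_w\kappa_w[Q_{vw}]_s.\]
We bound $I_v$ by \eqref{cross}, sum over $v$, and use \eqref{super} and $4\leq\kappa_w\leq5$. This gives
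\begin{align*}
2\frac d{ds}\sum_v[f_v]_s&\leq\sum_w\Big(\big(\tfrac{15}2-\kappa_w\big)\sum_{v\neq w}[Q_{vw}]_s-\kappa_w[Q_{ww}]_s\Big)\\
&\leq\sum_w\big(\tfrac{15}2-2\kappa_w\big)[Q_{ww}]_s\leq-\tfrac12\sum_w[Q_{ww}]_s.
\end{align*}
Integrate from $s$ to $s'$ and let $\eps\downarrow0$. The energies converge by dominated convergence, because $0\leq f_v\lesssim\Tr P_v$. The integrals of $Q_{ww}$ converge by Lemma \ref{order}(i) and monotone convergence.
\end{proof}

\begin{lemma}[Changing one edge]\label{edge}
Suppose that $F$ and $F'$ have the same $01$ and $12$ components, and that all entries of $F_{20}$ and $F_{20}'$ have norm at most $\eta\leq1$. Then for $s\geq1$,
\[|\E(s;F')-\E(s;F)|\lesssim\eta\sum_{x,y}\|F_{20}'(x,y)-F_{20}(x,y)\|_1.\]
\end{lemma}

\begin{proof}
Interpolate linearly between $F$ and $F'$, and denote the derivative along the segment by a dot. Only $P_0$ and $P_2$ change. For $\{v,w\}=\{0,2\}$, the derivative of $\frac23\Tr P_v^{3/2}$ is
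\[2\Re\Tr(\dot W_{wv}P_v^{1/2}W_{vw}).\]
This follows from \eqref{hess} for $P_v+\eps$, since the derivatives converge uniformly as $\eps\to0$. The Cauchy--Schwarz inequality for rows and columns, with \eqref{weights}, gives
\[\|(P_v^{1/2}W_{vw})(x,y)\|\leq\|P_v(x,x)\|^{1/2}\|(W_{wv}W_{vw})(y,y)\|^{1/2}\lesssim\eta\,\omega_v(x)^{1/2}\omega_w(y)^{1/2}.\]
Hence the derivative is $O\big(\eta\sum_{x,y}\omega_v(x)\omega_w(y)\|\dot F_{vw}(x,y)\|_1\big)$. Integrate along the segment and apply $[\cdot]_s$, using \eqref{weights} again.
\end{proof}

\subsection{The trilinear form}

Write
\begin{align*}
\Delta(x_0,x_1,x_2)&:=\tau\big(F_{01}(x_0,x_1)F_{12}(x_1,x_2)F_{20}(x_2,x_0)\big),\\
\Lambda(s;F)&:=\sum_{x_0,x_1,x_2}K_s(x_0+x_1+x_2)\,\Delta(x_0,x_1,x_2).
\end{align*}

\begin{lemma}[The energy controls the form]\label{form}
For $1\leq s<s'$,
\[|\Lambda(s';F)-\Lambda(s;F)|\lesssim\E(s;F)-\E(s';F).\]
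\end{lemma}

\begin{proof}
Let $\tilde W_{vw}$ and $\tilde R_v$ be formed as above, but with all three variances equal to $5s$. Set
\[\tilde D_v:=\diag_x\Big(\frac{\partial_{p_v}g_{4s}(x-p_v)}{g_{5s}(x-p_v)}\Big),\]
so that $\|\tilde D_v\|\lesssim s^{-1/2}$.

Let $\kappa(v)$ be the permutation with $4$ in position $v$, and form $R_v,D_v$ with $\kappa=\kappa(v)$. The weights at the other two vertices agree with those in $\tilde R_v$. Thus $\tilde R_v^*\tilde D_v\tilde R_v=R_v^*D_vR_v$. Also $R_v^*R_v\leq2\tilde R_v^*\tilde R_v$, because $g_{4s}\leq2g_{5s}$. Proposition \ref{mixed} and Lemma \ref{order}(i) now give
\[\Big|\sum_{x_0,x_1,x_2}\Delta(x_0,x_1,x_2)\prod_vg_{4s}'(x_v-p_v)\Big|\lesssim s^{-1/2}\sum_vQ_v^{\kappa(v)}.\]
Integrate the expression inside the modulus against $g_{s/2}'(p_0+p_1+p_2)\,dp$. By \eqref{Kder} and the bound $|g_{s/2}'|\lesssim s^{-1/2}g_s$, we obtain
\[|\partial_s\Lambda(s;F)|\lesssim\sum_v[Q_v^{\kappa(v)}]_s.\]
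The claim follows from Lemma \ref{dissipation}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smoothjump}]
Let $c_1,\dots,c_m\in\M$ have norm at most $\eta\leq1$. Define $F^{(j)}$ by
\begin{gather*}
F^{(j)}_{01}(x_0,x_1):=\alpha^{x_0+x_1}\beta^{-x_0}(a),\qquad F^{(j)}_{12}(x_1,x_2):=\alpha^{-x_2}\beta^{x_1+x_2}(b),\\
F^{(j)}_{20}(x_2,x_0):=\alpha^{-x_2}\beta^{-x_0}(c_j).
\end{gather*}
Applying $\alpha^{x_2}\beta^{x_0}$ inside the trace shows that $\Delta(x_0,x_1,x_2)=\tau(\xi_nc_j)$, where $n=x_0+x_1+x_2$. By Lemma \ref{form}, followed by \eqref{size} and Lemma \ref{edge},
\begin{align*}
\sum_{j=1}^m\big|\Lambda(4^j;F^{(j)})&-\Lambda(4^{j-1};F^{(j)})\big|\\
&\lesssim\E(1;F^{(1)})+\sum_{j=1}^{m-1}\big|\E(4^j;F^{(j+1)})-\E(4^j;F^{(j)})\big|\\
&\lesssim L^2\Big(1+\eta\sum_{j=1}^{m-1}\|c_{j+1}-c_j\|_1\Big).
\end{align*}
The number of triples in $\{-L,\dots,L\}^3$ with sum $n$ is at most $9L^2$, and is $(3+o(1))L^2$ for fixed $n$. By dominated convergence, $L^{-2}\Lambda(4^i;F^{(j)})\to3\tau(B_ic_j)$ as $L\to\infty$. So $(B_j)$ satisfies \eqref{dualest} with an absolute constant, and Lemma \ref{dual} applies.
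\end{proof}

\section{Triple averages for general systems}\label{general}

We pass from $B_j$ to $A_N$ by separating long and short variations, as in \cite{JKRW}. For a finite interval $I\subset\Z$, put $A_I:=|I|^{-1}\sum_{n\in I}\xi_n$. A \emph{dyadic interval} is a set $(m2^i,(m+1)2^i]\cap\Z$ with $m\in\Z$ and $i\geq0$. For $0\leq\ell\leq j$, define
\[\rho_{j,\ell}:=\max\big\{\|A_I-A_{2^j}\|_2:\ I\subset(-2^j,2^j]\text{ dyadic},\ |I|=2^{j-\ell}\big\}.\]
The following estimate is proved in Appendix \ref{spectral}.

\begin{proposition}[Shifted square function]\label{square}
For every $\ell\geq0$, we have $\sum_{j\geq\ell}\rho_{j,\ell}^2\lesssim(\ell+1)^3$.
\end{proposition}

\begin{lemma}[Comparison at dyadic times]\label{compare}
We have $\sum_{j\geq0}\|A_{2^j}-B_j\|_2^2\lesssim1$.
\end{lemma}

\begin{proof}
Fix $j$. For $0\leq\ell\leq j$, let $\phi_\ell$ be obtained by averaging the function $K_{4^j}$ on $\Z$ over each dyadic interval of length $2^{j-\ell}$. Put $\phi_{-1}:=0$. Then $\phi_j=K_{4^j}$, and since $K_1$ is a Schwartz function,
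\[|\phi_\ell(n)-\phi_{\ell-1}(n)|\lesssim2^{-\ell-j}(1+2^{-j}|n|)^{-2}.\]
For a dyadic interval $I$ of length $2^{j-\ell}$, let $u_I:=\sum_{n\in I}(\phi_\ell-\phi_{\ell-1})(n)$. Summing over all dyadic intervals of length at most $2^j$, we have
\[B_j=\sum_Iu_IA_I,\qquad\sum_Iu_I=\sum_nK_{4^j}(n)=1+O(2^{-j}).\]
Group the intervals by $\ell$ and by the least $r\geq0$ with $I\subset(-2^{j+r},2^{j+r}]$. Within one group, the $|u_I|$ sum to $O(2^{-\ell-r})$. Comparing both $A_I$ and $A_{2^j}$ with $A_{2^{j+r}}$ gives
\[\|B_j-A_{2^j}\|_2\lesssim2^{-j}+\sum_{\ell=0}^j\sum_{r\geq0}2^{-\ell-r}(\rho_{j+r,\ell+r}+\rho_{j+r,r}).\]
Take the $\ell^2$ norm in $j$, and apply Minkowski's inequality and Proposition \ref{square}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By homogeneity we may assume $\|a\|,\|b\|\leq1$. We may also assume $\lambda\leq1$, since otherwise $J_\lambda=0$. For $2^j\leq N<2^{j+1}$ and $0\leq\ell\leq j$, let $N_\ell$ be the largest multiple of $2^{j-\ell}$ not exceeding $N$. Then
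\begin{equation}\label{decomp}
A_N=B_j+(A_{2^j}-B_j)+\sum_{\ell\geq1}x_N^{(\ell)},
\end{equation}
where $x_N^{(\ell)}:=A_{N_\ell}-A_{N_{\ell-1}}$ for $\ell\leq j$, and $x_N^{(\ell)}:=0$ for $\ell>j$.

As sequences in $N$, the first two terms of \eqref{decomp} have $J_{\lambda/3}\lesssim\lambda^{-2}$. For the first this is Proposition \ref{smoothjump}. For the second it follows from Lemmas \ref{compare} and \ref{basic}(ii).

Fix $\ell\geq1$. For each $j\geq\ell$, the sequence $x^{(\ell)}$ is constant on each of $2^\ell$ consecutive blocks of $[2^j,2^{j+1})$. A non-zero value has the form
\[A_M-A_{M'}=\frac{M-M'}M\big(A_{(M',M]}-A_{M'}\big),\]
where $M'<M$ are consecutive multiples of $2^{j-\ell}$ in $[2^j,2^{j+1})$. Here $A_{M'}$ is an average of the $A_I$ over dyadic intervals $I\subset(0,2^{j+1}]$ of length $2^{j-\ell}$. Hence
\[\|A_M-A_{M'}\|_2\leq2^{1-\ell}\rho_{j+1,\ell+1}.\]
Put $\lambda_\ell:=\lambda/(6\ell^2)$. Lemma \ref{basic}(ii), with one term for each block, and Proposition \ref{square} give
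\[J_{\lambda_\ell}(x^{(\ell)})\lesssim\lambda_\ell^{-2}\,2^\ell4^{-\ell}\sum_{j\geq\ell}\rho_{j+1,\ell+1}^2\lesssim\lambda^{-2}\ell^72^{-\ell}.\]
This is summable in $\ell$, and $\sum_\ell\lambda_\ell\leq\lambda/3$. Lemma \ref{basic}(i) completes the proof.
\end{proof}

\section{Closing remarks}\label{closing}

The order $\lambda^{-2}$ in Theorem \ref{main} is attained by a standard martingale example. Let $\alpha$ be composition with $x\mapsto x+1$ on the dyadic integers, and let $b=1$. Given $\lambda\leq1/3$, put $M:=\lfloor1/(3\lambda)\rfloor$. Let $(S_i)$ be simple random walk from $0$ with steps $\pm3\lambda$, stopped on reaching $\pm3\lambda M$. It makes $M^2$ steps on average, so for some $m$ it makes at least $M^2/2$ steps on average up to time $m$.

Drive these $m$ steps by the binary digits in positions $mq,(m-1)q,\dots,q$, in that order, and set $a:=S_m$. Then $\|a\|\leq1$. Averaging over $2^{iq+1}$ consecutive integers averages out the digits in positions $0,\dots,iq$, and a carry reaches position $(i+1)q$ with probability at most $2^{1-q}$. Outside a set whose measure tends to zero as $q\to\infty$, we therefore have $A_{2^{iq+1}}=S_{m-i}$ for all $0\leq i\leq m$. Each step of the walk is a jump larger than $2\lambda$, so $J_\lambda((A_N))\geq M^2/4\gtrsim\lambda^{-2}$ for large $q$.

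Two questions are not addressed here. One is whether Theorem \ref{main} has a version with $L^p$ norms of $a$ and $b$ on the right. The other is almost uniform convergence for $k\geq4$ in asymptotically abelian systems. The latter contains the problem of pointwise convergence for longer classical averages, and Theorem \ref{universal} shows that some such hypothesis is necessary.

\appendix

\section{An application of the spectral theorem}\label{spectral}

We prove Proposition \ref{square}. The argument uses the telescoping idea of Kova\v c \cite{Kov} and of \cite{DKST}, in a spectral form. For $j\geq0$, let
\[\Theta_j:=\{\theta\in(-\pi,\pi]:\ \pi2^{-j-1}<|\theta|\leq\pi2^{-j}\}.\]
These sets partition $(-\pi,\pi]\setminus\{0\}$. Put $\gamma:=\alpha\beta^{-1}$, regarded also as a unitary operator on $L^2(\tau)$.

\begin{lemma}[Telescoping along diagonals]\label{tele}
Let $\phi$ be a shift commuting with $\gamma$, and let $\|x\|\leq1$. Let $\mu_h$ be the spectral measure of $u_h:=x^*\phi^h(x)$ with respect to $\gamma$, and set
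\[m(i,j):=2^{-i}\sum_{|h|<2^i}\mu_h(\Theta_j)\qquad(i,j\geq0).\]
Then $\sum_{i-j=r}m(i,j)\lesssim1$ for every $r\in\Z$.
\end{lemma}

\begin{proof}
With $y_n:=\gamma^n(x)x^*$, the trace property gives
\[\Gamma(h,n):=\langle u_h,\gamma^nu_h\rangle=\tau\big(x\gamma^n(x^*)\,\phi^h(\gamma^n(x)x^*)\big)=\langle y_n,\phi^hy_n\rangle.\]
So $\Gamma$ is positive definite in each variable separately, and $|\Gamma|\leq1$. The probability weights $\Phi_L(n):=L^{-1}(1-|n|/L)_+$ satisfy
\[\widehat\Phi_L(\theta)=\frac{\sin^2(L\theta/2)}{L^2\sin^2(\theta/2)},\qquad\widehat\Phi_L(\theta)-\widehat\Phi_{2L}(\theta)=\widehat\Phi_L(\theta)\sin^2(L\theta/2)\geq0.\]
It follows that
\[c(i,j):=\sum_{h,n}\Phi_{2^i}(h)\Phi_{2^j}(n)\Gamma(h,n)\]
lies in $[0,1]$ and is non-increasing in each of $i$ and $j$.

On $\Theta_j$ we have $\widehat\Phi_{2^j}-\widehat\Phi_{2^{j+1}}\geq2/\pi^2$. For $|h|<2^i$ we have $\Phi_{2^{i+1}}(h)\geq2^{-i-2}$. Hence
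\[m(i,j)\lesssim c(i+1,j)-c(i+1,j+1)\leq c(i+1,j)-c(i+2,j+1),\]
and the right side telescopes along $i-j=r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{square}]
For $i,\ell\geq0$, let $\eps_{i,\ell}$ be the maximum of $\big|\|A_I\|_2^2-\|A_{2^i}\|_2^2\big|$ over intervals $I\subset(-2^{i+\ell},2^{i+\ell}]$ of length $2^i$. We first show that
\begin{equation}\label{epssum}
\sum_{i\geq0}\eps_{i,\ell}\lesssim\ell+1.
\end{equation}
Put $u_h:=a^*\alpha^h(a)$ and $v_h:=b\beta^h(b^*)$. Moving the first factor to the end of the trace gives
\[\langle\xi_n,\xi_{n+h}\rangle=\tau\big(\beta^n(b^*)\,\alpha^n(u_h)\,\beta^{n+h}(b)\big)=\tau\big(\alpha^n(u_h)\beta^n(v_h^*)\big)=\langle v_h,\gamma^nu_h\rangle.\]
Write $I=I_0+t$, where $I_0=(0,2^i]$ and $|t|\leq2^{i+\ell}$. Then
\[\|A_I\|_2^2-\|A_{I_0}\|_2^2=4^{-i}\sum_{|h|<2^i}\Big\langle v_h,(\gamma^t-1)\sum_{n\in I_0\cap(I_0-h)}\gamma^nu_h\Big\rangle.\]
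The spectral multiplier applied to $u_h$ vanishes at $\theta=0$. On $\Theta_j$ it is
\[O\big(\min(2^{i+\ell-j},1)\min(2^i,2^j)\big).\]
The total variation of the mixed spectral measure of two vectors is at most half the sum of their spectral measures. Let $m$ and $m'$ be the quantities in Lemma \ref{tele} for $(x,\phi)=(a,\alpha)$ and $(b^*,\beta)$. We obtain
\[\eps_{i,\ell}\lesssim\sum_{j\geq0}\min(2^{\ell+i-j},1,2^{j-i})\big(m(i,j)+m'(i,j)\big).\]
By that lemma, the sum over $i$ is $O\big(\sum_{r\in\Z}\min(2^{\ell+r},1,2^{-r})\big)$, which proves \eqref{epssum}.

Next, let $\delta_{i,\ell}$ be the maximum of $\|A_I-A_{I'}\|_2$ over adjacent intervals $I,I'\subset(-2^{i+\ell},2^{i+\ell}]$ of length $2^i$. The parallelogram law gives
\[\tfrac14\|A_I-A_{I'}\|_2^2=\tfrac12\big(\|A_I\|_2^2+\|A_{I'}\|_2^2\big)-\|A_{I\cup I'}\|_2^2,\]
and so
\[\tfrac14\delta_{i,\ell}^2\leq\|A_{2^i}\|_2^2-\|A_{2^{i+1}}\|_2^2+\eps_{i,\ell}+\eps_{i+1,\ell}.\]
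Telescoping and \eqref{epssum} yield $\sum_i\delta_{i,\ell}^2\lesssim\ell+1$.

Finally, let $I\subset(-2^j,2^j]$ be dyadic of length $2^{j-\ell}$. Passing to the dyadic parent $\ell$ times, we reach either $(0,2^j]$ or its neighbour $(-2^j,0]$. Therefore
\[\rho_{j,\ell}\leq\sum_{r=0}^\ell\delta_{j-r,r}.\]
By Minkowski's inequality, $(\sum_{j\geq\ell}\rho_{j,\ell}^2)^{1/2}\lesssim(\ell+1)^{3/2}$.
\end{proof}

\section{A group theory construction}\label{groups}

We prove Proposition \ref{group}. For $k=4$ and a single set $E_\sigma$, the presentation below is that of \cite[Appendix B]{AET}. We analyse it using non-positive curvature, which works for every $k\geq4$.

Let $G$ have generators $e^\sigma_{j,m}$, for $0\leq j<k$ and $m\in\Z$, and relators
\begin{equation}\label{relators}
e^\sigma_{0,m}\,e^\sigma_{1,m+r}\cdots e^\sigma_{k-1,m+(k-1)r}\qquad(m\in\Z,\ r\in E_\sigma).
\end{equation}
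We call $m$ the \emph{position} of the letters $(e^\sigma_{j,m})^{\pm1}$. Increasing all positions by one defines an automorphism $T$. Set $e_j^\sigma:=e^\sigma_{j,0}$.

Consider the link of a vertex in the Cayley complex of this presentation. It has two vertices for each generator, one for each end of the corresponding edge, and one edge for each corner of a relator. All letters in \eqref{relators} have exponent $+1$, so the link is bipartite. Two cyclically consecutive letters determine $\sigma,m,r$ and the corner, so the link has no multiple edges. Hence every non-trivial closed path without backtracking in the link has at least four edges.

\begin{lemma}[Aperiodicity]
The automorphism $T$ is aperiodic.
\end{lemma}

\begin{proof}
We use the following criterion \cite[Theorem II.5.4 and Lemma II.5.6]{BH}. A simply connected Euclidean polygonal complex with finitely many shapes of cells has unique geodesics if every injective loop in every vertex link has angular length at least $2\pi$.

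Make each $2$-cell of the Cayley complex a regular Euclidean $k$-gon of side one. All angles are at least $\pi/2$, so the criterion applies. For $n\neq0$, the map $T^n$ is a cellular isometry fixing the vertex $\id$. It changes the label of every edge and every $2$-cell, so its only fixed points are vertices. If it fixed $g\neq\id$, it would fix the whole geodesic from $\id$ to $g$, which is impossible.
\end{proof}

\begin{lemma}[Short relations]\label{short}
A non-empty reduced word of length at most $k$ that represents $\id$ is a cyclic permutation of a relator or of its inverse.
\end{lemma}

\begin{proof}
Let $w$ be a shortest non-empty reduced word representing $\id$, and let $L$ be its length. Take a reduced van Kampen diagram for $w$ \cite[Chapter V]{LS}. Its boundary is a simple closed curve, since a repeated vertex would give a shorter such word. So the diagram is a disc, with $f\geq1$ faces and $V$ interior vertices, say. It has $(kf+L)/2$ edges, and Euler's formula gives
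\[4V=4-2L+2kf-4f.\]
Because the diagram is reduced, the corners around an interior vertex form a closed path without backtracking in the link. Each interior vertex thus has at least four corners. If $L_1$ boundary vertices have exactly one corner, counting corners gives $kf\geq4V+2L-L_1$. Therefore
\[L\geq L_1\geq4+(k-4)f\geq k.\]
Any word as in the statement is consequently a shortest one, and has $L=L_1=k$. Each pair of consecutive boundary edges is then a pair of consecutive sides of one face. So the boundary is that of a single face.
\end{proof}

\begin{proof}[Proof of Proposition \ref{group}]
It remains to decide when $\prod_{j\in S}T^{jn}(x_j)=\id$. The stated condition is sufficient by \eqref{relators}.

Conversely, the letters of this word have strictly increasing positions $jn$, so the word is reduced. If it represents $\id$, Lemma \ref{short} applies. The positions in a relator are strictly increasing, as $E_\sigma\subset\N$. Since $k\geq4$, no other cyclic permutation of the relator, and no cyclic permutation of its inverse, has increasing positions. The word is therefore a relator \eqref{relators} with $m=0$ and $r=n$. This means that $|S|=k$, $n\in E_\sigma$ and $x_j=e_j^\sigma$ for all $j$.
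\end{proof}

\end{document}
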